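# Generic kinks are asymptotically stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a criterion for the asymptotic stability of kinks of $\phi_{tt}-\phi_{xx}+W'(\phi)=0$, at every velocity and under all small perturbations in the energy space. It allows any number of internal modes, rationally dependent frequencies, and Fermi golden rules that degenerate to finite order. It needs no symmetry and no repulsivity. We then show that the criterion holds for an open and dense set of potentials, and for every potential near the $\phi^4$ potential that has no threshold resonance.

## 1. Introduction

### 1.1 Setting

We study
$$\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad (t,x)\in\mathbb R^2. \tag{1.1}$$
Let $\mathcal W$ be the set of $W\in C^\infty([-1,1])$ with
$$W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)=m_\pm^2>0,\qquad W>0\text{ on }(-1,1).$$
It carries the $C^\infty$ topology, and each $W$ is extended smoothly to $\mathbb R$. Put $m=\min m_\pm$.

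The kink $H$ solves $H'=\sqrt{2W(H)}$, $H(\pm\infty)=\pm1$. For $|c|<1$ and $\gamma=(1-c^2)^{-1/2}$, let $\mathbf H_c(x)=(H(\gamma x),-c\gamma H'(\gamma x))$. We write $\boldsymbol\phi=(\phi,\phi_t)$.

Following [KMMV], the kink is **asymptotically stable** if the following holds for every $c_0\in(-1,1)$. Whenever $\|\boldsymbol\phi(0)-\mathbf H_{c_0}\|_{H^1\times L^2}$ is small enough, there are $c_\pm\in(-1,1)$ and $y\in C^1(\mathbb R)$ such that
$$\dot y(t)\to c_\pm,\qquad \boldsymbol\phi(t,\cdot+y(t))\to\mathbf H_{c_\pm}\ \text{ in }H^1_{\rm loc}\times L^2_{\rm loc}\qquad(t\to\pm\infty).$$

The operator $L=-\partial_x^2+V$, $V=W''(H)$, has essential spectrum $[m^2,\infty)$ and simple eigenvalues $0=\lambda_0^2<\lambda_1^2<\dots<\lambda_N^2<m^2$. Its real normalized eigenfunctions are $Y_0\propto H'$ and the *internal modes* $Y_1,\dots,Y_N$. Put $\lambda=(\lambda_1,\dots,\lambda_N)$, and let $\mathcal B_\omega$ be the space of bounded solutions of $Lg=\omega^2g$. Our spectral hypothesis is the absence of a threshold resonance:

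**(A)** $\mathcal B_m=\{0\}$.

Fix $j\ge1$, and let $n_j$ be the least integer with $n_j\lambda_j>m$. Starting from $u_1=Y_j$, define
$$G_n=\sum_{p=2}^n\frac{W^{(p+1)}(H)}{p!}\sum_{\substack{l_1+\dots+l_p=n\\ l_i\ge1}}u_{l_1}\cdots u_{l_p},\qquad u_n=-(L-n^2\lambda_j^2)^{-1}G_n\quad(2\le n<n_j), \tag{1.2}$$
provided these inverses exist. The Fermi golden rule for the single mode $j$ is

**(FGR$_j$)** $\int G_{n_j}\,g\neq0$ for some $g\in\mathcal B_{n_j\lambda_j}$.

If $2\lambda_j>m$, this reads $\int W'''(H)Y_j^2g\ne0$.

### 1.2 Previous results

*Odd perturbations.* Kowalczyk, Martel and Muñoz [KMM1] treated the $\phi^4$ kink. Kowalczyk and Martel [KM] treated a class of models with one internal mode. Cuccagna and Maeda [CM] allowed any number of modes, under three assumptions:

- the potential obtained from $V$ by Darboux transformations is repulsive;
- the frequencies satisfy no low-order integer relation among themselves or with $m$;
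- a Fermi golden rule holds for every minimal resonant monomial in the mode amplitudes.

*General perturbations.* Kowalczyk, Martel, Muñoz and Van Den Bosch [KMMV] proved asymptotic stability under a repulsivity condition that forces $N=0$. Chen, Li and Yang [CLY] recently proved it for $N=1$ and $2\lambda_1>m$, assuming repulsivity and (FGR$_1$).

The paper [CLY] also reports an independent preprint of Kowalczyk and Martel on moving kinks with multiple internal modes. I have not seen that preprint and cannot compare hypotheses, so I claim no priority for the passage from one mode to several in itself.

For results on data in weighted spaces, see [KK, CL, CDKP].

### 1.3 Results

Let $K\ge2$, and write $|k|=\sum|k_j|$ for $k\in\mathbb Z^N$. Consider the condition

**(B$_K$)** $|k\cdot\lambda|\ne m_\pm$ for $|k|\le K-1$.

It is automatic for $K=2$. Under (B$_K$), Section 3 constructs a polynomial profile, depending on the mode amplitudes $z\in\mathbb C^N$, by an explicit recursion. Formula (3.2) then defines a function $\beta(z)$ that measures the radiation emitted by this profile. Our nonlinear hypothesis is

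**(C$_K$)** $|z|^K\le C\beta(z)$ near $z=0$.

Both conditions are void if $N=0$.

**Theorem 1.** *Assume (A), and assume (B$_K$) and (C$_K$) for some $K\ge2$. Then the kink is asymptotically stable.*

*Moreover, let $a>0$. If $\delta=\|\boldsymbol\phi(0)-\mathbf H_0\|_{H^1\times L^2}$ is small enough, the amplitudes $z$ and the radiation $\eta$ in the decomposition (4.4) satisfy*
$$\int_{\mathbb R}\Big(|z|^{2K}+\|e^{-a|x|}\eta\|_{H^1\times L^2}^2\Big)dt\le C_a\delta^2,\qquad \lim_{t\to\pm\infty}z(t)=0. \tag{1.3}$$

*If $W$ is even and $H$ and $\boldsymbol\phi(0)$ are odd, then (1.3) and local convergence to $\mathbf H_0$ hold under the odd version of the hypotheses, in which only odd eigenfunctions and odd elements of $\mathcal B_\omega$ are retained.*

**Corollary 2.** *Assume (A). The conclusions of Theorem 1 hold if $N=0$, and in each of the following cases.*

1. *With $K=n_1$, (B$_K$) holds, $k\cdot\lambda\ne0$ for $0<|k|\le2K$, and (FGR$_j$) holds for every $j$.*
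2. *$2\lambda_1>m$, and (FGR$_j$) holds for every $j$. No arithmetic condition is needed.*
3. *$N=1$, and for some $K$ condition (B$_K$) holds and $\beta\not\equiv0$. Here (FGR$_1$) may fail.*

**Theorem 3.** *The kink is asymptotically stable for every $W$ in an open and dense subset of $\mathcal W$. The same is true within the class of even potentials, still with no symmetry imposed on the perturbation.*

**Theorem 4.** *There is a neighbourhood of $W_0=\frac12(1-\phi^2)^2$ in $\mathcal W$ in which (A) alone implies asymptotic stability.*

The repulsivity conditions of [CM, KMMV, CLY] all imply (A). Thus the odd version of case 1 contains the stability theorem of [CM], case 2 contains that of [CLY], and the case $N=0$ contains that of [KMMV] for smooth $W$.

Compared with [CM], Theorem 1 removes symmetry, repulsivity and independence of the frequencies. Case 1 replaces the golden rules for all minimal monomials by $N$ conditions, and (C$_K$) allows even these to fail. Theorem 3 proves that the remaining hypotheses are generic. This needs an argument because $W$ determines both $L$ and the nonlinearity, so the two cannot be varied independently. Theorem 4 also applies when the $\phi^4$ resonance turns into a second internal mode, a case left open in [CLY].

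Hypothesis (A) cannot simply be deleted: the sine-Gordon kink has $N=0$ and is not asymptotically stable (see [KMMV]). The $\phi^4$ kink also violates (A), and its stability under general perturbations is not settled here.

### 1.4 Method and credit

We use the following ideas from earlier work:

- refined profiles [CM];
- the first virial estimate and its treatment of cubic terms [KMM2], in a Lorentz-adapted form [KMMV];
- a resolvent bound in place of the second virial estimate [CM2, CDM];
- testing against a truncated generalized eigenfunction [KM];
- a corrected velocity inside the virial functional [CLY].

There are three new ingredients. First, we normalize the profile by its centre of energy and boost it exactly. This gives a velocity of bounded variation, whatever the order of the golden rule. Second, interpolation in time replaces independence of the frequencies. Third, perturbations of $W$ concentrated near a vacuum give genericity.

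## 2. Preliminaries

We write $\langle f,g\rangle=\int fg$ and $\|f\|=\|f\|_{L^2}$. Let $P_c$ be the orthogonal projection onto $\{Y_0,\dots,Y_N\}^\perp$. Let $\mathcal S$ be the space of smooth functions whose derivatives of all orders are $O(e^{-\sigma|x|})$ for some $\sigma>0$. After a reflection and a translation, $m=m_+\le m_-$ and $\int xH'^2=0$.

The conserved energy and momentum are
$$E=\int\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi),\qquad P=-\int\phi_t\phi_x .$$
We use orbital stability [KMMV, Theorem 1]: if $\delta=\|\boldsymbol\phi(0)-\mathbf H_{c_0}\|_{H^1\times L^2}$ is small, the solution is global and
$$\sup_t\inf_y\|\boldsymbol\phi(t,\cdot+y)-\mathbf H_{c_0}\|_{H^1\times L^2}\le C_{c_0}\delta .$$
Only values of $W$ near $[-1,1]$ therefore matter. We may assume that $W''$ is bounded and that $W(\phi)$ is comparable to $\operatorname{dist}(\phi,\{\pm1\})^2$ on $\mathbb R$.

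For real $\tau$ put $k_\pm=(\tau^2-m_\pm^2)^{1/2}\in[0,\infty)\cup i(0,\infty)$. The Jost solutions of $Lf=\tau^2f$ satisfy $f_\pm\sim e^{\pm ik_\pm x}$ at $\pm\infty$. Their Volterra equations (see [DT]), integrated from infinity and from $0$ respectively, give on $\pm x\ge0$
$$|f_\pm|+\frac{|f_\pm'|}{\langle\tau\rangle}\lesssim e^{-|x|\operatorname{Im}k_\pm},\qquad |f_\mp|+\frac{|f_\mp'|}{\langle\tau\rangle}\lesssim\langle x\rangle e^{|x|\operatorname{Im}k_\pm}, \tag{2.1}$$
uniformly in $\tau$. The Wronskian $\mathfrak w(\tau)=f_-'f_+-f_-f_+'$ is continuous, and $|\mathfrak w(\tau)|\sim2|\tau|$ as $|\tau|\to\infty$.

**Lemma 2.1.** *Let $|\omega|\ne m_\pm$, and let $h\in\mathcal S$ be orthogonal to $\mathcal B_\omega$. Then $h=(L-\omega^2)\psi$ for some $\psi\in\mathcal S$, unique up to an eigenfunction.*

*Proof.* For $|\omega|<m$ this is the Fredholm alternative, with the usual exponential decay. For $|\omega|>m$, take a suitably normalized fundamental system $e_1,e_2$ with $e_1=f_-$, and put
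$$\psi(x)=e_1(x)\int_x^\infty e_2h-e_2(x)\int_x^\infty e_1h .$$
This solves the equation and decays exponentially at $+\infty$.

If $|\omega|>m_-$, orthogonality lets us replace both integrals $\int_x^\infty$ by $-\int_{-\infty}^x$. If $|\omega|<m_-$, we can do so in the second integral, and $e_1$ decays at $-\infty$ at the rate at which $e_2$ grows. In both cases $\psi$ decays exponentially at $-\infty$. ∎

**Lemma 2.2.** *Assume (A). Let $\tau\in\mathbb R$, and let $v\in H^1$ and $h_0,h_1,h_2\in L^2$ be compactly supported, with $(L-\tau^2)v=h_0+\tau h_1+\partial_xh_2$. Then, uniformly in $\tau$ and in the supports,*
$$\|\langle x\rangle^{-2}v\|\lesssim\|h_0\|_{L^1}+\|h_1\|_{L^1\cap L^2}+\|h_2\|_{L^1\cap L^2}+\sum_j|\langle v,Y_j\rangle| .$$

*Proof.* Fix $\tau_0\in(\lambda_N,m)$. For $|\tau|\le\tau_0$, use $L^1\subset H^{-1}$ and the uniform boundedness of $(L-\tau^2)^{-1}P_c:H^{-1}\to H^1$.

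For $|\tau|\ge\tau_0$ the Wronskian does not vanish. Below $m$ this is because there is no eigenvalue, and at $m$ it is (A). Above $m$, the constant $\operatorname{Im}(\bar ff')$ is positive for $f_+$ and nonpositive for $f_-$, so these solutions are independent. Hence $|\mathfrak w|\gtrsim\langle\tau\rangle$.

By (2.1), the kernel $G(x,x')=f_-(\min(x,x'))f_+(\max(x,x'))/\mathfrak w$ satisfies $\langle\tau\rangle|G|+|\partial_{x'}G|\lesssim\langle x\rangle$. Since $v$ has compact support,
$$v(x)=\int\big(G\,(h_0+\tau h_1)-\partial_{x'}G\,h_2\big)\,dx',$$
and the estimate follows. ∎

## 3. The profile at rest

Assume (B$_K$). A monomial $z^\mu=z^{\mu_+}\bar z^{\mu_-}$ has *frequency* $\omega_\mu=\lambda\cdot(\mu_+-\mu_-)$. A polynomial has frequency $\omega$ if all its monomials do.

For $|\omega|>m$ put $\mathcal C_\omega=e^{-x^2}\mathcal B_\omega$. The space $\mathcal B_\omega$ has a real basis, so its pairing with $\mathcal C_\omega$ is nondegenerate. By Lemma 2.1, $\mathcal S=(L-\omega^2)\mathcal S\oplus\mathcal C_\omega$ when $|\omega|\ne m_-$.

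We look for polynomials of degree less than $K$,
$$\Psi(z,x)=H+\sum_{j\ge1}(z_j+\bar z_j)Y_j+\sum_{2\le|\mu|<K}z^\mu\psi_\mu,\qquad Z_j=-i\lambda_jz_j+\sum_{\substack{2\le|\mu|<K\\ \omega_\mu=\lambda_j}}Z_{j\mu}z^\mu,$$
with $\Psi$ real and $\psi_\mu\in\mathcal S$. Put $D=\sum_j(Z_j\partial_{z_j}+\bar Z_j\partial_{\bar z_j})$. On polynomials of frequency $\omega$ we have $D=-i\omega+D_1$, where $D_1$ preserves frequency and raises the order of vanishing. Define
$$\Pi=D\Psi,\qquad r=D^2\Psi-\Psi_{xx}+W'(\Psi),\qquad \Xi=\int x\big(\tfrac12\Pi^2+\tfrac12\Psi_x^2+W(\Psi)\big)dx .$$
The residual $r$ is $O(|z|^2)$, and $\Xi(0)=0$.

**Lemma 3.1.** *There is a unique choice of coefficients such that, for $2\le|\mu|<K$:*

- *the coefficient of $z^\mu$ in $r$ lies in $\mathcal C_{\omega_\mu}$ if $|\omega_\mu|>m$, lies in $\mathbb CH'$ if $\omega_\mu=0$, and vanishes otherwise;*
- *$\psi_\mu\perp Y_j$ if $|\omega_\mu|=\lambda_j>0$;*
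- *the coefficient of $z^\mu$ in $\Xi$ vanishes if $\omega_\mu=0$.*

*Proof.* We use induction on $|\mu|$. The coefficient of $z^\mu$ in $r$ is $(L-\omega_\mu^2)\psi_\mu+h_\mu$, where $h_\mu\in\mathcal S$ depends on lower degrees. If $\omega_\mu=\lambda_j>0$ there is the additional term $-2i\lambda_jZ_{j\mu}Y_j$, and if $\omega_\mu=-\lambda_j$ there is its conjugate counterpart.

Lemma 2.1 gives a unique solution of the first two requirements, except that a multiple of $H'$ can be added to $\psi_\mu$ when $\omega_\mu=0$. In that case the coefficient of $z^\mu$ in $\Xi$ is a known quantity plus
$$\int x\big(H'\psi_\mu'+H''\psi_\mu\big)=-\langle H',\psi_\mu\rangle .$$
So the third requirement fixes the multiple. Uniqueness shows that $\Psi$ is real. ∎

Let $r_*$ be the Taylor polynomial of $r$ of degree $K$, split by frequency:
$$r=r_*+O(|z|^{K+1}e^{-\sigma|x|}),\qquad r_*=\sum_\omega r_\omega . \tag{3.1}$$
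With $g$ running over a fixed real basis of $\mathcal B_\omega$, define
$$\beta(z)^2=\sum_{|\omega|>m}\ \sum_g\ \sum_{l=0}^K\big|D_1^l\langle r_\omega(z),g\rangle\big|^2 . \tag{3.2}$$

*Proof of Corollary 2.* We verify (C$_K$).

In case 1, independence implies that $Z_i$ is $z_i$ times a polynomial in $|z_1|^2,\dots,|z_N|^2$. The recursion for the coefficients of the pure powers $z_j^n$ is therefore (1.2). Every monomial of degree at most $K$ and frequency $n_j\lambda_j$ is $z_j^{n_j}$ times a product of factors $|z_i|^2$. Hence
$$\langle r_{n_j\lambda_j},g\rangle=z_j^{n_j}\big(\langle G_{n_j},g\rangle+O(|z|^2)\big),$$
and $\beta\gtrsim\sum_j|z_j|^{n_j}\gtrsim|z|^K$.

In case 2, take $K=2$. Given $z\ne0$, let $j$ be the largest index with $z_j\ne0$. Every quadratic monomial of frequency $2\lambda_j$ other than $z_j^2$ contains some $z_i$ with $i>j$. So $\langle r_{2\lambda_j}(z),g\rangle=z_j^2\langle G_2,g\rangle$, which is nonzero for some $g$. Homogeneity gives $\beta\gtrsim|z|^2$.

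In case 3, some $\langle r_\omega,g\rangle$ is a nonzero polynomial of degree at most $K$. It has the form $z^nQ(|z|^2)$ or $\bar z^nQ(|z|^2)$, so its modulus is $\gtrsim|z|^K$ near $0$. ∎

Let $\mathcal J$ be the ideal of polynomials generated by the quantities $D_1^l\langle r_\omega,g\rangle$ in (3.2) and by all monomials of degree $K$. It is invariant under $D$, under $D_1$, and under taking frequency components. We say that a smooth function lies in $\mathcal J$ if its Taylor polynomial of degree $K-1$ does. Elements of $\mathcal J$ are $O(|z|^2)$. Under (C$_K$) they are $O(\beta)$.

**Lemma 3.2.** *The polynomial $r_*$ is a finite sum of terms $b(z)h(x)$ with $b\in\mathcal J$ and $h\in\mathcal S$. The momentum $P_0(z)=-\langle\Pi,\Psi_x\rangle$ lies in $\mathcal J$.*

*Proof.* By Lemma 3.1, $r\equiv b_0H'$ modulo $\mathcal J$, where $b_0$ has frequency zero. Integration by parts gives
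$$D\Xi=P_0+\langle x\Pi,r\rangle,\qquad DP_0=-\langle r,\Psi_x\rangle . \tag{3.3}$$
Write $[\,\cdot\,]_0$ for the part of frequency zero. Since $[\Xi]_0\equiv0$, eliminating $P_0$ from (3.3) yields
$$b_0\,[\langle H',\Psi_x\rangle]_0\equiv D\big(b_0\,[\langle x\Pi,H'\rangle]_0\big)\pmod{\mathcal J}.$$
The bracket on the left is nonzero at $z=0$, while the bracket on the right vanishes there. Thus $b_0\equiv\mathcal Tb_0$ for a linear operator $\mathcal T$ that preserves $\mathcal J$ and raises the order of vanishing. Iterating $K$ times gives $b_0\in\mathcal J$, which proves the first claim.

Now (3.3) gives $[P_0]_0\in\mathcal J$ and $DP_0\in\mathcal J$. On a component of frequency $\omega\ne0$, the operator $D=-i\omega+D_1$ is invertible modulo $\mathcal J$, because $D_1$ is nilpotent modulo $\mathcal J$. Hence $P_0\in\mathcal J$. ∎

## 4. Boost and modulation

From here to the end of Section 6 we assume (A), (B$_K$) and (C$_K$).

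### 4.1 The moving profile

Fix $\rho>0$ such that $|z|^K\lesssim\beta$ for $|z|\le2\rho$. Multiply $Z$ by a cutoff equal to $1$ for $|z|\le\rho$ and to $0$ for $|z|\ge2\rho$, and let $z^s$ be the resulting flow. In this subsection $D,\Pi,r$ are computed with the truncated field, while $r_*$ and $\beta$ are unchanged. Nothing changes for $|z|<\rho$.

For $|z|\le2\rho$, (3.1) and Lemma 3.2 give
$$|r-r_*|\lesssim|z|\beta e^{-\sigma|x|},\qquad |r_*|+|\partial_xr_*|+|Dr_*|\lesssim\beta e^{-\sigma|x|},\qquad |D\beta^2|\lesssim\beta^2. \tag{4.1}$$
Here we used $\beta\gtrsim1$ on $\rho\le|z|\le2\rho$. By Gronwall's inequality, $|z^s|\le e^{C|s|}|z|$ and $\beta(z^s)\le e^{C|s|}\beta(z)$. The derivatives of $z^s$ up to order three are $O(e^{C|s|})$.

For small $c$ and $z$ define
$$\Phi(c,z)(x)=\big(\Psi,\ \gamma(\Pi-c\Psi_x)\big)(z^{-\gamma cx},\gamma x).$$
Then $\Phi(c,0)=\mathbf H_c$.

**Lemma 4.1.** *After decreasing $\sigma$, the function $\Phi-\mathbf H_0$ and its derivatives in $(x,c,z)$ up to order three are $O(e^{-\sigma|x|})$. Moreover,*
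$$\gamma^{-1}D\Phi-c\,\partial_x\Phi=\big(\Phi_2,\ \partial_x^2\Phi_1-W'(\Phi_1)+R\big),\qquad |R-r_*(z)|\lesssim(|c|+|z|)\beta e^{-\sigma|x|}, \tag{4.2}$$
$$P(\Phi)=cE(\Phi)+O(\beta). \tag{4.3}$$

*Proof.* For small $c$, the growth $e^{C|c||x|}$ of the flow is absorbed by the spatial decay. This gives the first assertion.

The function $U(\tau,\xi)=\Psi(z^\tau,\xi)$ solves $U_{\tau\tau}-U_{\xi\xi}+W'(U)=r(z^\tau,\xi)$. By the group law, its Lorentz transform $U(\gamma(t-cx),\gamma(x-ct))$ has Cauchy data $\Phi(c,z^{t/\gamma})(x-ct)$ at time $t$. Differentiating at $t=0$ gives the identity in (4.2), with $R=r(z^{-\gamma cx},\gamma x)$. The bound on $R-r_*$ follows from (4.1) and the mean value theorem.

For (4.3), put $\mathfrak p=-U_\tau U_\xi$ and $\mathfrak s=\frac12U_\tau^2+\frac12U_\xi^2-W(U)$. Then $\mathfrak p_\tau+\mathfrak s_\xi=-rU_\xi$. Let
$$Q(c)=\int(\mathfrak p+c\,\mathfrak s)(-c\xi,\xi)\,d\xi .$$
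Direct substitution gives $P(\Phi)-cE(\Phi)=Q(c)/\gamma$. Integrating $\mathfrak s(-c\xi,\xi)$ by parts against $\xi$, we find
$$Q'(c)=-\int\xi\,(\mathfrak p_\tau+\mathfrak s_\xi)(-c\xi,\xi)\,d\xi=O(\beta).$$
Finally, $Q(0)=P_0=O(\beta)$ by Lemma 3.2. ∎

We now fix $\sigma\le1$ so small that also $Y_j,Y_j'=O(e^{-\sigma|x|})$.

### 4.2 Modulation

Let $\delta=\|\boldsymbol\phi(0)-\mathbf H_0\|_{H^1\times L^2}$ be small. At the origin, the derivatives of $\Phi(c,z)(\cdot-y)$ in $y,\ c,\ \operatorname{Re}z_j,\ \operatorname{Im}z_j$ are
$$(-H',0),\qquad(0,-H'),\qquad(2Y_j,0),\qquad(0,2\lambda_jY_j).$$
They form a basis of $\ker P_c\times\ker P_c$. Orbital stability and the implicit function theorem give $C^1$ parameters $y,c,z$ on $\mathbb R$ such that
$$\boldsymbol\phi(t,\cdot+y)=\Phi(c,z)+\eta,\qquad P_c\eta_i=\eta_i,\qquad |c|+|z|+\|\eta\|_{H^1\times L^2}\lesssim\delta . \tag{4.4}$$

Put $q=\partial_x\eta_1$ and $\mathcal D=\partial_t-\dot y\,\partial_x$. Let
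$$F(t,x,s)=W(\Phi_1+s)-W(\Phi_1)-W'(\Phi_1)s .$$
This function and its partial derivatives $F_t,F_x,F_s$ are always evaluated at $s=\eta_1$. Note that $F_s=V\eta_1+O(\delta|\eta_1|)$. By (4.2),
$$\mathcal D\eta_1=\eta_2+f_1,\qquad \mathcal D\eta_2=\partial_xq-F_s+f_2, \tag{4.5}$$
where
$$f=-(0,R)+(\dot y-c)\partial_x\Phi-\dot c\,\partial_c\Phi-d_z\Phi\,(\dot z-Z/\gamma).$$

Let $0<\alpha\le\sigma/16$ be a small constant, chosen later, and put $w=(\cosh x)^{-\alpha}$. Define
$$\mathcal N^2=\int w^4(\eta_1^2+q^2+\eta_2^2),\qquad M=\mathcal N+\beta(z),$$
$$\ell=\|e^{-\sigma|x|/4}\eta_1\|,\qquad \mathcal Y=\|w\,\partial_x(w\eta_1)\|+\ell .$$
**Constants in $\lesssim$ and $O(\cdot)$ are independent of $\alpha$ and $\delta$.** Dependence on $\alpha$ is written $C_\alpha$, and $\delta$ is small depending on $\alpha$. We have $\mathcal Y\lesssim\mathcal N\le M\lesssim\delta$.

Let $\vartheta=\tanh x$. Then $w'=-\alpha\vartheta w$ and $(\vartheta w^2)'=w^2((1+2\alpha)\vartheta'-2\alpha)$. Integrating the last identity against $u^2$, where $u=w\eta_1$, gives $\alpha\|wu\|^2\le C\ell^2+\|wu\|\|wu_x\|$. Hence
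$$\alpha\|w^2\eta_1\|+\|w^2q\|\lesssim\mathcal Y. \tag{4.6}$$

Pairing (4.5) with $Y_j$ gives $\langle f_i,Y_j\rangle=O((|\dot y|+\delta)\mathcal N)$. By the basis property above,
$$|\dot y-c|+|\dot c|+|\dot z-Z/\gamma|\lesssim\beta+\delta\mathcal N,\qquad |\dot y|\lesssim\delta. \tag{4.7}$$
Thus $(1-P_c)f=O(\delta\mathcal Ne^{-\sigma|x|})$. Since $P_c$ annihilates the parameter derivatives of $\Phi$ at the origin, we conclude that
$$|f_1|+|\partial_xf_1|+|f_2+P_cr_*(z)|\lesssim\delta Me^{-\sigma|x|}. \tag{4.8}$$

### 4.3 A velocity of bounded variation

Let $p=\eta_2q$ and $\mathfrak e=\frac12\eta_2^2+\frac12q^2+F$. From (4.5),
$$\begin{aligned}
\mathcal Dp&=\partial_x(\tfrac12\eta_2^2+\tfrac12q^2-F)+S_1,\\
\mathcal D\mathfrak e&=\partial_xp+S_2,\\
\mathcal D(\eta_1\eta_2)&=\eta_2^2-q^2+\tfrac12\partial_x^2(\eta_1^2)-\eta_1F_s+f_1\eta_2+f_2\eta_1,
\end{aligned}\tag{4.9}$$
where
$$S_1=F_x+f_2q+\eta_2\partial_xf_1,\qquad S_2=F_t-\dot yF_x+\eta_2f_2+q\,\partial_xf_1+F_sf_1 .$$
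These identities hold in distributions for energy solutions. To see this, mollify (4.5) in $x$, which commutes with $\mathcal D$.

Since $|F_x|+|F_t|\lesssim e^{-\sigma|x|}\eta_1^2$, estimates (4.6) and (4.8) give
$$\int\langle x\rangle|S_1|\lesssim\ell^2+\beta\mathcal Y+\delta M^2,\qquad \int\langle x\rangle|S_2|\lesssim M^2 . \tag{4.10}$$
Define
$$\nu(t)=\frac{P(\boldsymbol\phi)+\int p}{E(\boldsymbol\phi)-\int\mathfrak e}.$$
The numerator is $P(\Phi)+O(\mathcal N)$ and the denominator is $E(\Phi)+O(\mathcal N)$, because only terms linear in $\eta$ with localized coefficients remain. By (4.3) and (4.7), and then by conservation of $E$ and $P$ together with (4.9)–(4.10),
$$|\nu-c|+|\nu-\dot y|\lesssim M,\qquad|\nu|\lesssim\delta,\qquad|\dot\nu|\lesssim M^2 . \tag{4.11}$$

## 5. Space-time estimates

Fix $T>0$ and write $\|\cdot\|_T$ for the norm of $L^2(-T,T)$. Put
$$\Delta=\delta+\delta^{1/2}\|M\|_T .$$
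All constants below are independent of $T$.

### 5.1 The virial estimate

**Lemma 5.1.** *We have*
$$\|\mathcal Y\|_T\lesssim\|\ell\|_T+\|\beta\|_T+C_\alpha\Delta,\qquad \|M\|_T\le C_\alpha\big(\|\mathcal Y\|_T+\|\beta\|_T+\Delta\big).$$

*Proof.* Put $\Lambda(x)=\int_0^xw^2$ and $\kappa=1-\nu^2$, and let
$$\mathfrak d=w(q+\nu\eta_2)+\kappa w'\eta_1,\qquad \mathcal K=\int w^2|\eta_1|^3,$$
$$I=\int\Lambda(p+\nu\mathfrak e)+\frac\kappa2\int w^2\eta_1\eta_2-\frac{\kappa\nu}4\int(w^2)'\eta_1^2 .$$
We have $|\Lambda|\le\min(|x|,C_\alpha)$, so $|I|\le C_\alpha\delta^2$.

Differentiate $I$ using (4.9) and (4.5). There are three kinds of error terms.

- Terms containing $\dot\nu$ are at most $C_\alpha\delta^2M^2$.
- Replacing $\dot y$ by $\nu$ costs $O(\delta M^2)$. This follows from (4.11) and the Cauchy–Schwarz bound $\int w^2(\eta_1^2+q^2+\eta_2^2)\lesssim\delta\mathcal N$.
- Terms containing $S_1$, $S_2$ or $f$ are $O(\ell^2+\beta\mathcal Y+\delta M^2)$, by (4.8), (4.10) and $|\nu|\lesssim\delta$.

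The remaining terms are
$$-\int w^2(q+\nu\eta_2)^2-\kappa\nu\int(w^2)'\eta_1\eta_2+\frac{\kappa(1+\nu^2)}4\int(w^2)''\eta_1^2+\kappa\int w^2\big(F-\tfrac12\eta_1F_s\big).$$
After completing the square, the first three equal
$$-\|\mathfrak d\|^2-\frac{\kappa^2}2\int w^2(\log w)''\eta_1^2 .$$
Since $(\log w)''=-\alpha\operatorname{sech}^2x$ and $F-\frac12\eta_1F_s=O(|\eta_1|^3)$, we obtain
$$\dot I+\|\mathfrak d\|^2\le C(\ell^2+\beta\mathcal Y+\mathcal K)+C_\alpha\delta M^2. \tag{5.1}$$

To control $\mathcal K$, let $I_3=\nu\int\vartheta w^2|\eta_1|^3$. Differentiate, substitute $\nu w\eta_2=\mathfrak d-wq-\kappa w'\eta_1$, and integrate the term containing $q$ by parts. This gives
$$\dot I_3=\kappa\int(\vartheta'+\alpha\vartheta^2)w^2|\eta_1|^3+3\int\vartheta w|\eta_1|\eta_1\mathfrak d+O(\delta M^2).$$
Here $\vartheta'+\alpha\vartheta^2\ge\alpha$, and the second integral is $O(\delta^{1/2}\mathcal K^{1/2}\|\mathfrak d\|)$. Therefore
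$$\int_{-T}^T\mathcal K\,dt\le C_\alpha\Big(\delta\int_{-T}^T\|\mathfrak d\|^2dt+\Delta^2\Big).$$
Insert this in the time integral of (5.1), and absorb the term containing $\mathfrak d$ by taking $\delta$ small. Since $\partial_x(w\eta_1)=\mathfrak d-\nu w\eta_2+\nu^2w'\eta_1$, we have $\mathcal Y\le\|\mathfrak d\|+\ell+C\delta\mathcal N$. The first estimate follows.

For the second, the last identity in (4.9) and (4.6) give
$$\|w^2\eta_2\|^2\le\frac d{dt}\int w^4\eta_1\eta_2+C_\alpha\big(\mathcal Y^2+\beta^2+\delta M^2\big).$$
Integrate in time and use (4.6) again. ∎

### 5.2 The local estimate

Let $\chi(x)=\chi_0(\alpha x)$, where $\chi_0$ is an even cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. On the support of $\chi$ we have $w\ge e^{-2}$. By (4.6),
$$\chi L\eta_1=L(\chi\eta_1)+\mathfrak c,\qquad \mathfrak c=2\chi'q+\chi''\eta_1,\qquad\|\mathfrak c\|\lesssim\alpha\mathcal Y. \tag{5.2}$$

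**Lemma 5.2.** *For small $\alpha$,*
$$\|\mathcal Y\|_T\lesssim\|\beta\|_T+C_\alpha\Delta,\qquad \|M\|_T\le C_\alpha(\|\beta\|_T+\Delta).$$

*Proof.* Let $\zeta(t)$ be a cutoff equal to $1$ on $[-T,T]$, supported in $[-T-1,T+1]$, with $|\zeta'|\lesssim1$. The function $v=\zeta\chi\eta_1$ satisfies $(\partial_t^2+L)v=h_0+\partial_th_1+\partial_xh_2$, where
$$h_0=\zeta'\chi\eta_2+\zeta\big(\chi f_2-\mathfrak c+\chi(V\eta_1-F_s)-\dot y\chi'\eta_2\big),$$
$$h_1=\zeta'\chi\eta_1+\zeta\chi(\dot yq+f_1),\qquad h_2=\zeta\chi\dot y\eta_2 .$$
All these functions are supported in $|x|\le2/\alpha$. The times $T\le|t|\le T+1$ contribute at most $C_\alpha\delta$ to the norms below. By (4.8), (5.2) and Cauchy–Schwarz,
$$\|h_0\|_{L^1_xL^2_t}\lesssim\|\beta\|_T+\alpha^{1/2}\|\mathcal Y\|_T+C_\alpha\Delta,\qquad \|h_1\|_{L^2_{t,x}}+\|h_2\|_{L^2_{t,x}}\le C_\alpha\Delta .$$

For $|x|\ge1/\alpha$ we have $e^{-\sigma|x|/4}\lesssim\alpha^2w^2$. Together with (4.6) and $\eta_1\perp Y_j$, this gives
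$$|\langle\chi\eta_1,Y_j\rangle|\lesssim\alpha\mathcal Y,\qquad \ell\lesssim\|\langle x\rangle^{-2}\chi\eta_1\|+\alpha\mathcal Y .$$
Take the Fourier transform in $t$ and apply Lemma 2.2. Minkowski's inequality and Plancherel's theorem yield
$$\|\ell\|_T\lesssim\|\beta\|_T+\alpha^{1/2}\|\mathcal Y\|_T+C_\alpha\Delta .$$
Combine this with Lemma 5.1 and take $\alpha$ small. ∎

### 5.3 Damping of the internal modes

**Lemma 5.3.** *Let $b\in\mathcal J$ be a polynomial of frequency $\omega$, evaluated at $z(t)$. For every $\varepsilon>0$,*
$$\|D_1b\|_T+\|\dot b+i\omega b\|_T\le\varepsilon\|\beta\|_T+C_\varepsilon\Delta .$$

*Proof.* Each $b_l=D_1^lb$ lies in $\mathcal J$. So $b_l=O(\beta)$, and its differential is $O(|z|)$. By (4.7),
$$\dot b_l+i\omega b_l=b_{l+1}+O(\delta M).$$
The operator $\frac d{dt}+i\omega$ is formally skew-adjoint. One integration by parts therefore gives, for $l\ge1$,
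$$\|b_l\|_T^2\le\|b_{l-1}\|_T\|b_{l+1}\|_T+C\Delta^2\lesssim\|\beta\|_T\|b_{l+1}\|_T+\Delta^2 .$$
By (C$_K$), $b_K=O(|z|^{K+2})=O(\delta\beta)$, so $\|b_K\|_T\lesssim\Delta$. Downward induction on $l$ now gives $\|b_l\|_T\le\varepsilon\|\beta\|_T+C_\varepsilon\Delta$ for $1\le l\le K$ and every $\varepsilon>0$. ∎

**Lemma 5.4.** *For small $\alpha$, $\|\beta\|_T\le C_\alpha\Delta$.*

*Proof.* Take $\omega$ and $g$ as in (3.2), and put
$$b=\langle r_\omega,g\rangle,\qquad A(t)=\langle\eta_2-i\omega\eta_1,\chi g\rangle .$$
Then $|A|\le C_\alpha\mathcal N$. The functions $g,g'$ are bounded, and $g\perp Y_j$ for all $j$. By (5.2), $|\langle\mathfrak c,g\rangle|\lesssim\alpha^{1/2}\mathcal Y$. Hence (4.5) and (4.8) give
$$\dot A+i\omega A=-b-\sum_{\omega'\ne\omega}\langle r_{\omega'},g\rangle+O\big(\alpha^{1/2}(\mathcal Y+\beta)+C_\alpha\delta M\big). \tag{5.3}$$
Multiply by $\bar b$ and integrate over $[-T,T]$. After integration by parts, Lemma 5.3 bounds the left side by
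$$C_\alpha\delta^3+C_\alpha\big(\varepsilon\|\beta\|_T+C_\varepsilon\Delta\big)\|M\|_T .$$

For $\omega'\ne\omega$, the polynomial $\tilde b=\langle r_{\omega'},g\rangle$ lies in $\mathcal J$ by Lemma 3.2. We have
$$i(\omega-\omega')\bar b\tilde b=\frac d{dt}(\bar b\tilde b)-\overline{(\dot b+i\omega b)}\,\tilde b-\bar b\,\big(\dot{\tilde b}+i\omega'\tilde b\big).$$
By Lemma 5.3, it follows that $|\int_{-T}^T\bar b\tilde b|\lesssim\delta^4+(\varepsilon\|\beta\|_T+C_\varepsilon\Delta)\|\beta\|_T$.

These bounds control $\|b\|_T^2$, that is, the terms with $l=0$ in (3.2). Lemma 5.3 controls the terms with $l\ge1$. Summing and using Lemma 5.2, we get for $0<\varepsilon<1$
$$\|\beta\|_T^2\le\big(C\alpha^{1/2}+C_\alpha\varepsilon\big)\|\beta\|_T^2+C_{\alpha,\varepsilon}\,\Delta\big(\|\beta\|_T+\Delta\big).$$
Choose first $\alpha$ small, and then $\varepsilon$ small. ∎

## 6. Proof of Theorem 1

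### 6.1 The case $c_0=0$

Fix $\alpha\le a/2$ small enough for Section 5. Lemmas 5.2 and 5.4 give $\|M\|_T\le C_\alpha(\delta+\delta^{1/2}\|M\|_T)$. For small $\delta$, letting $T\to\infty$ gives
$$\int_{\mathbb R}M^2\,dt\le C_\alpha\delta^2 .$$
With (C$_K$), this is the integral bound in (1.3). Since $\dot z$ is bounded, $z(t)\to0$ as $t\to\pm\infty$.

By (4.5), $|\frac d{dt}\mathcal N^2|\lesssim M^2$. So $\mathcal N^2$ and its derivative are integrable, and $\mathcal N(t)\to0$. By (4.11), $\nu$ has limits $c_\pm$, and $c$ and $\dot y$ have the same limits. The local convergence to $\mathbf H_{c_\pm}$ now follows from (4.4).

### 6.2 General $c_0$

By d'Alembert's formula, a solution of locally finite energy has the form $A_1(x+t)+A_2(x-t)+A_3(t,x)$, with $A_1,A_2\in H^1_{\rm loc}$ and $A_3\in C^1$. This class is Lorentz invariant.

Suppose the Cauchy data of a sequence of solutions converge in $H^1_{\rm loc}\times L^2_{\rm loc}$. Finite speed of propagation and Gronwall's inequality give convergence of $A_1,A_2$ in $H^1_{\rm loc}$ and of $A_3$ in $C^1_{\rm loc}$. So the Cauchy data converge locally in every Lorentz frame.

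Let $\boldsymbol\phi(0)$ be $\delta$-close to $\mathbf H_{c_0}$, and put
$$\tilde\phi(t,x)=\phi\big(\gamma_0(t+c_0x),\gamma_0(x+c_0t)\big),\qquad\gamma_0=(1-c_0^2)^{-1/2}.$$
The energy of $\phi(t)$ in $|x|\ge R+|t|$ tends to $0$ as $R\to\infty$, uniformly in $t$. In particular $\tilde\phi(0,x)\to\pm1$ as $x\to\pm\infty$.

Integrate the local conservation laws over the region between the lines $t=0$ and $t=c_0x$, truncated at $|x|=R$. By the same exterior bound, the lateral fluxes averaged over $R\in[R_0,2R_0]$ tend to $0$ as $R_0\to\infty$. Hence
$$E(\tilde{\boldsymbol\phi})=\gamma_0(E-c_0P)(\boldsymbol\phi)=E(\mathbf H_0)+O_{c_0}(\delta^2),$$
where we used that $\mathbf H_{c_0}$ is a critical point of $E-c_0P$.

Translate so that $\tilde\phi(0,0)=H(0)$. At $t=0$, Bogomolny's identity reads
$$E(\tilde{\boldsymbol\phi})-E(\mathbf H_0)=\tfrac12\|\tilde\phi_t\|^2+\tfrac12\big\|\tilde\phi_x-\sqrt{2W(\tilde\phi)}\big\|^2 .$$
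Since $\sqrt{2W}$ is Lipschitz, Gronwall's inequality gives $\tilde{\boldsymbol\phi}(0)\to\mathbf H_0$ locally as $\delta\to0$. The energy outside a large interval is then small, and it controls the $H^1\times L^2$ distance to the vacua there. Thus $\tilde{\boldsymbol\phi}(0)\to\mathbf H_0$ in $H^1\times L^2$.

Section 6.1 now applies to $\tilde\phi$ and gives a timelike $C^1$ world line $(t,\tilde y(t))$. Its Lorentz image is a graph $(t,y(t))$, and $\dot y$ has limits $c_\pm$ by the addition law for velocities. The translates of $\tilde\phi$ along its world line converge locally to moving kinks. Since local convergence holds in every frame once it holds in one, the same is true of $\phi$.

### 6.3 Odd solutions

Work throughout with odd functions. Lemma 2.1 holds in this class, by taking the odd part of $\psi$.

In Lemma 2.2, work on $x>0$ and replace $f_-$ by the solution with data $(0,\langle\tau\rangle)$ at $x=0$. The Wronskian becomes $\langle\tau\rangle f_+(0)$. It vanishes only at an odd eigenvalue or an odd resonance, and the kernel bounds are unchanged.

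In Section 3, $L$ is invertible on odd functions, and $\Xi$, $P_0$ and $b_0$ vanish by parity. Sections 4, 5 and 6.1 then apply with $c=y=\nu=0$. ∎

## 7. Proof of Theorem 3

Let $\mathcal G$ be the set of $W$ satisfying (A) and, if $N\ge1$, both
$$k\cdot\lambda\notin\{0,\pm m_+,\pm m_-\}\qquad\text{for }0<|k|\le2n_1 \tag{7.1}$$
and all the conditions (FGR$_j$). By Corollary 2, it suffices to show that $\mathcal G$ is open and dense. These conditions do not depend on the centring of $H$.

### 7.1 Openness

Normalize $H(0)=0$. The function $\sqrt{2W(h)}/(1-h^2)$ is smooth and positive on $[-1,1]$, and depends continuously on $W$. It follows that, locally in $W$ and for some $\sigma>0$,
$$e^{\sigma|x|}\big(W^{(p)}(H)-W^{(p)}(\pm1)\big)\in L^\infty(\pm x>0)$$
depends continuously on $W$ for each $p$. The Jost solutions and $\mathfrak w$ are therefore jointly continuous in $(W,\tau)$.

So (A) is an open condition, and it keeps eigenvalues away from the threshold. Under (A), $N$ is locally constant, and $\lambda_j$ and $Y_j$ vary continuously. Then (7.1) is open and makes each $n_j$ locally constant. The $u_n$ vary continuously in $H^1$, and hence the $G_n$ vary continuously in $L^1$. Finally, $\mathcal B_{n_j\lambda_j}$ has a basis that is pointwise continuous and locally uniformly bounded in $W$. So (FGR$_j$) is open.

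### 7.2 Density of the spectral conditions

We perturb the kink and recover the potential from
$$W_\varepsilon(H_\varepsilon)=\tfrac12(H_\varepsilon')^2 . \tag{7.2}$$
In this section a dot denotes $\partial_\varepsilon$ at $\varepsilon=0$.

Take $H_\varepsilon'=c_\varepsilon e^{\varepsilon B}H'$, where $B'\in C_c^\infty$ and $c_\varepsilon$ is chosen so that $H_\varepsilon(\pm\infty)=\pm1$. Near each vacuum, $W_\varepsilon$ is a rescaling of $W$ with the same mass. Thus $W_\varepsilon\to W$ in $\mathcal W$. From $V=H'''/H'$ we get
$$\dot V=\frac{(H'^2B')'}{H'^2},\qquad \langle\dot V,Q\rangle=-\int H'^2B'\Big(\frac Q{H'^2}\Big)' .$$
So we can make $\langle\dot V,Q\rangle\ne0$ unless $Q$ is a multiple of $H'^2$. If $W$ and $Q$ are even, we can take $B$ even.

If $f$ is a threshold resonance, then $\dot{\mathfrak w}(m)$ is a nonzero multiple of $\langle\dot V,f^2\rangle$. Since $f$ has a nonzero limit at $+\infty$, an arbitrarily small perturbation achieves (A).

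For $k\ne0$ we have $k\cdot\dot\lambda=\langle\dot V,\sum_jk_jY_j^2/(2\lambda_j)\rangle$. The functions $Y_0^2,\dots,Y_N^2$ have distinct decay rates, so they are linearly independent. Each relation excluded in (7.1) can therefore be destroyed by an arbitrarily small perturbation. Since $n_1$ is locally bounded, finitely many such steps achieve (7.1).

### 7.3 Density of the golden rules

Assume (A) and (7.1). By openness, it suffices to achieve (FGR$_j$) for one $j$ at a time. Put
$$\kappa_l=(m^2-l^2\lambda_j^2)^{1/2},\quad d_l=m-\kappa_l\quad(0\le l<n_j),\qquad \kappa_{n_j}=i(n_j^2\lambda_j^2-m^2)^{1/2}.$$
The sequence $d_l$ is strictly convex, with $d_0=0$. Hence, for every partition $l_1+\dots+l_p=n\le n_j$ with $p\ge2$,
$$\sum_id_{l_i}\le d_{n-1}+d_1,\qquad\text{and}\qquad d_{n-1}+d_1<d_n\ \text{ if }n<n_j. \tag{7.3}$$
Equality holds in the first inequality only for the partition $\{n-1,1\}$.

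Let $s_n=\kappa_{n-1}+\kappa_1$, so that $s_n>\operatorname{Re}\kappa_n$. The Green formula and induction give
$$u_l=O(e^{-\kappa_l|x|}),\qquad G_n=O(e^{-s_n|x|}).$$
Let $g_n\ne0$ be a real solution of $Lg=n^2\lambda_j^2g$ that is bounded at $-\infty$, and put $\Gamma_n=\langle G_n,g_n\rangle$. For $n<n_j$ we have
$$u_n(x)=(a_n+o(1))e^{-\kappa_nx}\qquad(x\to+\infty).$$
Here $a_1\ne0$. For $n\ge2$, the Green formula shows that $a_n$ is a nonzero multiple of $\Gamma_n$, and that $u_n=O(e^{-s_nx})$ at $+\infty$ if $\Gamma_n=0$.

Since $\Gamma_{n_j}\ne0$ implies (FGR$_j$), density follows by induction on $n$ from the next lemma.

**Lemma 7.1.** *Let $2\le n\le n_j$ and $a_{n-1}\ne0$. Suppose that $\Gamma_n=0$ if $n<n_j$, and that (FGR$_j$) fails if $n=n_j$. Then there are potentials arbitrarily close to $W$ with $\Gamma_n\ne0$.*

*Proof.* In both cases there is $u_n\in\mathcal S$ with $(L-n^2\lambda_j^2)u_n=-G_n$ and $u_n=O(e^{-s_nx})$ at $+\infty$. For $n=n_j$ it is given by the formula in Lemma 2.1.

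Take a real $B\in C_c^\infty$ and a large $R$, and use (7.2) with
$$H_\varepsilon(x)=H(x)+\varepsilon e^{-mR}B(x-R).$$
For fixed $R$, the potential $W_\varepsilon$ equals $W$ near $\pm1$ and tends to $W$ in $\mathcal W$. It suffices to find $B$ and $R$ with $\dot\Gamma_n\ne0$.

*Step 1: the derivative.* Fix $\sigma_1\in(\operatorname{Re}\kappa_n,\kappa_{n-1})$. The functions $u_1,\dots,u_{n-1}$ are $C^1$ in $\varepsilon$ with values in $e^{-\sigma_1|x|}H^1$. Indeed, $u_1$ is a multiple of a Jost solution on each half-line, and the resolvent defining $u_l$ has kernel $O(e^{-\kappa_l|x-x'|})$. Choose $g_n^\varepsilon$ continuously in $\varepsilon$. With $u_n$ held fixed,
$$\Gamma_n^\varepsilon=\big\langle G_n^\varepsilon+(L_\varepsilon-n^2\lambda_{j,\varepsilon}^2)u_n,\ g_n^\varepsilon\big\rangle .$$
The first entry vanishes at $\varepsilon=0$. Therefore
$$\dot\Gamma_n=\big\langle\dot G_n+(\dot V-2n^2\lambda_j\dot\lambda_j)u_n,\ g_n\big\rangle . \tag{7.4}$$

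*Step 2: the coefficients.* The functions $V_p=W^{(p+1)}(H)$ satisfy $V_1=H'''/H'$ and $V_{p+1}=V_p'/H'$. At $+\infty$ we have $H'=C_0e^{-mx}(1+O(e^{-mx}))$, and this expansion can be differentiated. Put
$$v(s)=C_0^{-1}e^{ms}(B'''-m^2B')(s).$$
Each $\dot V_p$ is supported in $R+\operatorname{supp}B$, and as $R\to\infty$
$$\dot V_1(R+s)=v(s)+o(1),\quad \dot V_2(R+s)=e^{mR}\big(C_0^{-1}e^{ms}v'(s)+o(1)\big),\quad \dot V_p=O(e^{(p-1)mR}).$$
Consequently
$$\dot V_p\,u_{l_1}\cdots u_{l_p}=O\big(e^{(d_{l_1}+\dots+d_{l_p}-m)R}\big). \tag{7.5}$$
Eigenvalue perturbation theory gives $\dot\lambda_j=O(e^{-2\kappa_1R})$ and $\|\dot u_1\|_{H^1}=O(e^{-\kappa_1R})$. Differentiating (1.2) and using (7.3) and (7.5), we get by induction
$$\|\dot u_l\|_{H^1}=O(e^{-\kappa_lR})\qquad(l<n).$$

*Step 3: the dominant term.* Put $\xi=m+\kappa_n-s_n$. Then $\operatorname{Re}\xi>-\kappa_{n-1}$. We compare the terms of (7.4) with $e^{R\operatorname{Re}\xi}$.

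- Terms containing $\dot\lambda_j$ or some $\dot u_l$ are $O(e^{-\kappa_{n-1}R})$. Here we use that each contains an undifferentiated factor $u_{l'}$, and $u_{l'}g_n\in L^1$.
- The term $\langle\dot Vu_n,g_n\rangle$ is $O(e^{(\operatorname{Re}\xi-m)R})$.
- Terms of $\dot G_n$ containing $\dot V_p$ and a partition other than $\{n-1,1\}$ contribute $o(e^{R\operatorname{Re}\xi})$, by (7.3) and (7.5).

What remains is $\langle\dot V_2u_{n-1}u_1,g_n\rangle$, with a factor $\frac12$ if $n=2$.

Along a suitable sequence $R\to\infty$, the function $e^{-R\operatorname{Re}\kappa_n}g_n(R+s)$ tends to a nonzero multiple of $\operatorname{Re}e^{\kappa_ns}$. For $n<n_j$ this holds because $n^2\lambda_j^2$ is not an eigenvalue. For $n=n_j$ we choose $R$ to fix the phase. Along this sequence, $e^{-R\operatorname{Re}\xi}\,\dot\Gamma_n$ tends to a nonzero multiple of
$$a_{n-1}a_1\operatorname{Re}\int e^{\xi s}v'(s)\,ds=\frac{a_{n-1}a_1}{C_0}\operatorname{Re}\Big[\xi^2(\xi+m)(\xi+2m)\int e^{(\xi+m)s}B(s)\,ds\Big].$$
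If $n=n_j$, then $\xi$ is not real. If $n<n_j$, then $\xi=d_{n-1}+d_1-d_n\in(-m,0)$. In both cases $\xi^2(\xi+m)(\xi+2m)\ne0$. So the limit is nonzero for a suitable real $B$. ∎

Now let $W$ be even and $H$ odd. Use the odd perturbation $\varepsilon e^{-mR}(B(x-R)-B(-x-R))$, which keeps $W$ even. By induction, each $u_n$ and $G_n$ has a definite parity. Take for $g_n$ the solution with the parity of $G_n$.

For $n<n_j$, the solution $f_-$ is not an eigenfunction, so both its parity components are nonzero. Hence $a_n$ is still a nonzero multiple of $\Gamma_n$. The pairings in (7.4) are twice their restrictions to $x>0$, and the proof is otherwise unchanged. This proves Theorem 3. ∎

*Remark.* Both $N$ and $n_1$ are unbounded on $\mathcal G$. Indeed, keep the masses fixed and let $H'$ be constant on a long interval. Then $V=0$ there, and the min–max principle gives many small eigenvalues, which persist under perturbation. So Theorem 3 requires a criterion that allows arbitrarily many modes and golden rules of arbitrarily high order.

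## 8. Proof of Theorem 4

For $W_0$ we have $H=\tanh x$, $L=-\partial_x^2+6H^2-2$, $m=2$ and $W_0'''(H)=12H$. There is one internal mode, $H\operatorname{sech}x$, with $\lambda_1^2=3$. The threshold resonance is $3H^2-1$.

*The nearby spectrum.* Impose a Dirichlet condition at $0$. For $W_0$, each half-line operator has exactly one eigenvalue and no threshold resonance, and this persists for nearby $W$. Removing the Dirichlet condition adds at most one eigenvalue. Hence $N\in\{1,2\}$ near $W_0$.

As $W\to W_0$ we have $\lambda_1\to\sqrt3$, and $\lambda_2\to2$ whenever $\lambda_2$ exists. By Corollary 2(2), it remains to check the quadratic golden rules.

*The limiting integrals.* For $k>0$ the function
$$g_k=e^{ikx}(3H^2-1-k^2-3ikH)$$
solves $Lg_k=(4+k^2)g_k$. For a polynomial $h$ in $H$, let
$$J_k(h)=\lim_{\varepsilon\downarrow0}\int hg_ke^{-\varepsilon|x|}\,dx .$$
Integration by parts gives $J_k(Lh)=(4+k^2)J_k(h)$. We compute
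$$LH=4H^3,\qquad LH^3=-6H+16H^3-6H^5 . \tag{8.1}$$
Using $\int e^{ikx}\operatorname{sech}^2x\,dx=\pi k/\sinh(\pi k/2)$, we obtain
$$-\frac{k^2}4J_k(H)=J_k(H-H^3)=-\frac{i\pi k^2(4+k^2)}{8\sinh(\pi k/2)}\neq0 .$$
By (8.1),
$$J_k\big(H\,(H\operatorname{sech}x)^2\big)=2J_k(H)\quad\text{if }4+k^2=12,$$
$$J_k\big(H\,(3H^2-1)^2\big)=-32J_k(H)\quad\text{if }4+k^2=16 .$$
The first identity gives (FGR$_1$) near $W_0$ by continuity.

*The second mode.* Consider any sequence $W\to W_0$ with $N=2$. Rescale $Y_2$ to equal $f_+(\cdot\,;\lambda_2)$, and take $g=f_+(\cdot\,;2\lambda_2)$. Then $Y_2$ tends locally to $\frac12(3\tanh^2x-1)$, and $g$ tends locally to a nonzero multiple of $g_{\sqrt{12}}$. On $x<0$, $Y_2$ is a multiple of $f_-$, with coefficient tending to $1$.

On each half-line, $W'''(H)Y_2^2g$ is the sum of two parts. One is $O(e^{-\sigma|x|})$ uniformly along the sequence. The other is a combination of exponentials $e^{(-2\kappa\pm ik)|x|}$ with convergent coefficients, where $\kappa\downarrow0$ and $k\to\sqrt{12}$.

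Apply dominated convergence to the first part and integrate the second explicitly. It follows that $\int W'''(H)Y_2^2g$ tends to a nonzero multiple of $J_{\sqrt{12}}\big(H(3H^2-1)^2\big)$, which is nonzero. So (FGR$_2$) holds near $W_0$ whenever $N=2$. ∎

## References

- **[CDKP]** G. Chen, G. Y. Diebou, A. Kairzhan, F. Pusateri, *Global dynamics for the 1d quartic Klein–Gordon equation with an internal mode*, arXiv:2610.06456.
- **[CDM]** S. Cuccagna, D. Del Santo, M. Maeda, *The virial–Kato method and the asymptotic stability of solitons of the generalized Benjamin, Bona and Mahony equation*, arXiv:2610.41549.
- **[CL]** G. Chen, J. Lührmann, *Asymptotic stability of the sine-Gordon kink*, preprint (2024).
- **[CLY]** G. Chen, Y. Li, Z. Yang, *Asymptotic stability of moving kinks with an internal mode*, arXiv:2611.13279.
- **[CM]** S. Cuccagna, M. Maeda, *Asymptotic stability of kink with internal modes under odd perturbation*, NoDEA 30 (2023); arXiv:2203.13468.
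- **[CM2]** S. Cuccagna, M. Maeda, *The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$*, J. Funct. Anal. 288 (2025).
- **[DT]** P. Deift, E. Trubowitz, *Inverse scattering on the line*, Comm. Pure Appl. Math. 32 (1979), 121–251.
- **[KK]** E. Kopylova, A. Komech, *On asymptotic stability of moving kink for relativistic Ginzburg–Landau equation*, Comm. Math. Phys. 302 (2011).
- **[KM]** M. Kowalczyk, Y. Martel, *Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode*, arXiv:2203.04143.
- **[KMM1]** M. Kowalczyk, Y. Martel, C. Muñoz, *Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space*, J. Amer. Math. Soc. 30 (2017), 769–798.
- **[KMM2]** M. Kowalczyk, Y. Martel, C. Muñoz, *Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes*, J. Eur. Math. Soc. 24 (2022).
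- **[KMMV]** M. Kowalczyk, Y. Martel, C. Muñoz, H. Van Den Bosch, *A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models*, Ann. PDE 7 (2021), Paper 10; arXiv:2008.01276.
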